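\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\fr}{{}^\frown}
\newcommand{\force}{\Vdash}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\uhr}{{\upharpoonright}}
\newcommand{\po}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\M}{\mathcal{M}_\kappa}
\newcommand{\bk}{\mathfrak{b}_\kappa}
\newcommand{\dk}{\mathfrak{d}_\kappa}
\newcommand{\kk}{{}^\kappa\kappa}
\DeclareMathOperator{\GCH}{GCH}
\DeclareMathOperator{\SCH}{SCH}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\non}{non}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dom}{dom}
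\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\otp}{otp}

\title{On Cicho\'n's Diagram at Inaccessible Cardinals and the Singular Cardinal Hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\kappa$ be a strongly inaccessible cardinal and $\M$ the ideal of $\kappa$-meager sets. From supercompact cardinals we construct models in which $\cov(\M)=\kappa^+$, while $\bk$, $\dk$, $\non(\M)$ and $2^\kappa$ take any regular values allowed by Cicho\'n's diagram. We prove that large cardinals are needed: if $\add(\M)<\bk$ and $\dk<\cof(\M)$ hold together, then $\GCH$ fails on a club in $\kappa$. We also show that every division of the diagram and the splitting number into small and large values is consistent, provided it respects the known relations.
\end{abstract}

\section{Introduction}

Unlike their counterparts on $\omega$, simple configurations of cardinal invariants on a regular uncountable $\kappa$ may have large cardinal strength. The best understood example is the splitting number $s(\kappa)$, the least size of a family of sets such that every $a\in[\kappa]^\kappa$ is divided by one of them into two parts of size $\kappa$. After the work of T. Suzuki \cite{Suzuki} and J. Zapletal \cite{Zapletal}, O. Ben-Neria and M. Gitik \cite{BG} proved that $s(\kappa)=\kappa^{++}$ is equiconsistent with $o(\kappa)=\kappa^{++}$. They did so by replacing an iteration with a single Prikry type forcing. D. Raghavan and S. Shelah \cite{RS} later showed that $s(\kappa)\le\bk$, which attaches the splitting number to Cicho\'n's diagram. Here we ask about the whole diagram: which values are possible, and which of them require large cardinals?

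Throughout, $\kappa$ is strongly inaccessible. The bounding and dominating numbers of $(\kk,\le^*)$ are denoted by $\bk$ and $\dk$. The ideal $\M$ consists of the unions of $\kappa$ nowhere dense sets in the bounded topology. We write $f\ne^*g$, and call $f,g$ eventually different, if they agree only on a bounded set. By theorems of A. Landver and of A. Blass, T. Hyttinen and Y. Zhang (see \cite[Corollary 19]{BBFM}),
\begin{itemize}
\item $\cov(\M)$ is the least size of an $F\subseteq\kk$ such that every $g\in\kk$ is eventually different from some member of $F$;
\item $\non(\M)$ is the least size of an $F\subseteq\kk$ such that no $g\in\kk$ is eventually different from all members of $F$.
\end{itemize}
Moreover, $\add(\M)=\min(\bk,\cov(\M))$ and $\cof(\M)=\max(\dk,\non(\M))$ by \cite{BBFM}. The remaining relations are
\begin{equation}\label{diagram}
s(\kappa)\le\bk,\qquad \bk\le\dk,\qquad \bk\le\non(\M),\qquad \cov(\M)\le\dk .
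\end{equation}

J. Cummings and S. Shelah \cite{CS} determined the possible values of $\bk$, $\dk$ and $2^\kappa$. J. Brendle, A. Brooke-Taylor, S. Friedman and D. Montoya \cite{BBFM} analyzed the generalized Cohen and Hechler models, where $\bk=\non(\M)$ and $\cov(\M)=\dk$. Shelah \cite{Sh945} obtained $\cov(\M)<\dk$ at a supercompact cardinal. T. van der Vlugt's survey \cite{Vlugt} lists this as the only known separation of its kind, and describes the obstacles to further ones.

We show that the shape of the diagram at $\kappa$ depends on cardinal arithmetic at the singular cardinals below $\kappa$.

\begin{theorem}\label{thm-forcing}
Assume $\GCH$ and let $\kappa$ be an inaccessible limit of supercompact cardinals. Let $\lambda_b,\lambda_d,\lambda_n,\lambda$ be regular cardinals with $\kappa<\lambda_b\le\lambda_d\le\lambda$ and $\lambda_b\le\lambda_n\le\lambda$. There is a generic extension, preserving the inaccessibility of $\kappa$ and the cardinals above it, in which
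$$\cov(\M)=\kappa^+,\quad \bk=\lambda_b,\quad \dk=\lambda_d,\quad \non(\M)=\lambda_n,\quad 2^\kappa=\lambda .$$
\end{theorem}

\begin{theorem}\label{thm-zfc}
Suppose that $\kappa$ is inaccessible and $2^\delta=\delta^+$ for stationarily many cardinals $\delta<\kappa$. Then:
\begin{enumerate}
\item $\add(\M)=\bk$ or $\cof(\M)=\dk$.
\item If $\kappa$ is not Mahlo and $\cov(\M)<\non(\M)$, then $\cov(\M)=\dk$ or $\non(\M)=\bk$.
\end{enumerate}
\end{theorem}

Thus $\add(\M)<\bk\le\dk<\cof(\M)$ is consistent, but it refutes the singular cardinal hypothesis ($\SCH$) below $\kappa$. It therefore yields an inner model with $o(\delta)=\delta^{++}$ for some $\delta$ \cite{GitikSCH}, and it is impossible above a strongly compact cardinal \cite{Solovay}. At a non-Mahlo $\kappa$ the same is true of
$$\bk=\cov(\M)=\kappa^+<\dk=\non(\M)=\kappa^{++}.$$
On $\omega$ both patterns are obtained by ccc forcing. Special cases of Theorem \ref{thm-forcing} give the consistency of $\cov(\M)<\bk$ and of $\bk<\non(\M)$, asked for in \cite[Section 0]{Sh945} and \cite[Question 20]{BBFM}.

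Together with a few further models, Theorem \ref{thm-forcing} gives the analogue at $\kappa$ of the classical theorem that every two-valued assignment to Cicho\'n's diagram is consistent \cite[Chapter 7]{BJ}.

\begin{theorem}\label{thm-complete}
Label each of $s(\kappa),\bk,\dk,\cov(\M),\non(\M)$ as small or large, so that no inequality in \eqref{diagram} has a large left side and a small right side. Relative to an inaccessible limit of supercompact cardinals, it is consistent that $\kappa$ is inaccessible, $2^\kappa=\kappa^{++}$, the large invariants equal $\kappa^{++}$, and the small ones are at most $\kappa^+$.
\end{theorem}

Our upper and lower bounds on consistency strength do not match, and we do not treat $\kappa^+<\cov(\M)<\non(\M)$.

Let us explain how the forcing for Theorem \ref{thm-forcing} is found. Call $\la g_x\mid x<\lambda\ra$, where $\lambda>\kappa$ and $g_x\in\kk$, a \emph{Sierpi\'nski family} if every $h\in\kk$ is eventually different from $g_x$ for all but at most $\kappa$ many $x$. Such a family makes $\cov(\M)=\kappa^+$ and $\non(\M)\ge\lambda$. We want to fix $\bk$ and $\dk$ first, and then add a Sierpi\'nski family without adding unbounded functions. On $\omega$ a measure algebra does this.

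By Theorem \ref{thm-zfc}, over a model of $\SCH$ this cannot be done for arbitrary values without adding bounded subsets of $\kappa$. So we turn to Prikry type forcing. Radin forcing does add a Sierpi\'nski family (Section \ref{sec-radin}). But its measures live on $\kappa$, its generic club is dominating, and the prepared values of $\bk$ and $\dk$ are lost.

We therefore place the measures on cardinals $\theta_\alpha<\kappa$, and add functions $F_\alpha$ from $\lambda$ into $\theta_\alpha$. To keep $\kappa$ strong limit, the earlier functions must factor through the later ones. This is the design of Gitik's forcing with overlapping extenders \cite{GitikBlow}, which builds on C. Merimovich's work \cite{Mer}; see also S. Jirattikansakul \cite{Jir}. That forcing has a Cohen part at every level, so with $\kappa$ levels it lacks the $\kappa^+$-c.c.\ that we need when $2^\kappa>\kappa^+$. We remove all but finitely many of these parts by putting the measure on the Cohen poset itself, with every dense open set of measure one. Ultrafilters of this last kind also go back to Gitik; see \cite{GitikHB}.

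We write $q\le p$ when $q$ is stronger. A poset is $\theta$-closed if decreasing sequences of length less than $\theta$ have lower bounds.

\section{Forcing $\cov(\M)=\kappa^+$ with prescribed $\bk$, $\dk$ and $\non(\M)$}

Theorem \ref{thm-forcing} will be deduced from the following statement, which makes no assumption on $2^\kappa$.

\begin{theorem}\label{thm-P}
Let $\kappa$ be an inaccessible limit of supercompact cardinals and $\lambda>\kappa$ a cardinal. There is a $\kappa^+$-c.c.\ poset $\po$ of size at most $\lambda^\kappa$ which keeps $\kappa$ inaccessible and has these properties.
\begin{enumerate}
\item[(a)] For every name $\dot h$ for a member of $\kk$ there is $g\in\kk$ with $\force\dot h<^*\check g$.
\item[(b)] $\po$ adds a Sierpi\'nski family of size $\lambda$.
\item[(c)] $\po$ forces $\non(\M)\le\non(\M)^V\cdot\cf([\lambda]^\kappa,\subseteq)^V$.
\end{enumerate}
\end{theorem}

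Fix supercompact cardinals $\la\theta_\alpha\mid\alpha<\kappa\ra$ below $\kappa$ such that
$$\sigma_\alpha:=\aleph_0+\sup_{\beta<\alpha}\theta_\beta<\theta_\alpha .$$
Then $\alpha\le\sigma_\alpha$, and $\sigma_\kappa=\kappa$.

\subsection{Systems of measures}

We define $\eta$-systems by recursion on $\eta\le\kappa$. Each system $T$ has an underlying nonzero ordinal $X^T$.

Suppose that $\alpha$-systems have been defined. For a set $X$ let $\C_\alpha(X)$ consist of the pairs $c=(T^c,f^c)$, where $T^c\in V_{\theta_\alpha}$ is an $\alpha$-system and $f^c$ is a partial function from $X$ to $X^{T^c}$ of size less than $\theta_\alpha$. Put $c'\le c$ if $T^{c'}=T^c$ and $f^{c'}\supseteq f^c$. This poset is $\theta_\alpha$-closed and, by a $\Delta$-system argument, $\theta_\alpha^+$-c.c.

For $A\subseteq\C_\alpha(X)$ let $\supp(A)=\bigcup_{c\in A}\dom(f^c)$. If $f$ is defined and one-to-one on $\supp(A)$, then $f_*A$ is obtained by renaming each $x\in\supp(A)$ as $f(x)$ in these domains.

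\begin{definition}
An \emph{$\eta$-system} is a pair $S=(X,\la U_\alpha\mid\alpha<\eta\ra)$, where $X=X^S$ is a nonzero ordinal and $U_\alpha$ is a $\theta_\alpha$-complete ultrafilter on $\C_\alpha(X)$, such that (S1)--(S4) below hold for every $\alpha<\eta$. Here ``almost every'' refers to $U_\alpha$. An antichain $A\subseteq\C_\beta(X)$ is \emph{large in $S$} if $U_\beta$-almost every $c$ extends a member of $A$.
\begin{itemize}
\item[(S1)] Every dense open subset of $\C_\alpha(X)$ belongs to $U_\alpha$.
\item[(S2)] If $x\ne y$ are in $X$, then $f^c(x)\ne f^c(y)$ for almost every $c$.
\item[(S3)] If $y_c\in X^{T^c}$ for almost every $c$, then there is $x\in X$ such that $y_c=f^c(x)$ for almost every $c$.
\item[(S4)] Let $\beta<\alpha$ and let $A\subseteq\C_\beta(X)$ be an antichain. Then for almost every $c\in\C_\alpha(X)$, $f^c_*A$ is large in $T^c$ if and only if $A$ is large in $S$.
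\end{itemize}
\end{definition}

By (S1), (S2) and completeness, almost every $f^c$ is defined and one-to-one on a given set of size less than $\theta_\alpha$. So (S4) makes sense.

Every open set $O\in U_\alpha$ contains a large antichain: take one which is maximal in $O$ and apply (S1). Consequently, fewer than $\theta_\alpha$ large antichains have a common large refinement. Also, if a large antichain is divided into fewer than $\theta_\alpha$ parts, then one part is large.

\begin{lemma}\label{lem-exist}
Every nonzero ordinal $X$ carries a $\kappa$-system.
\end{lemma}

\begin{proof}
Suppose $S_\alpha=(X,\la U_\beta\mid\beta<\alpha\ra)$ has been constructed. Let $\chi$ be sufficiently large. Take $j:V\to M$ with critical point $\theta_\alpha$, $j(\theta_\alpha)>\chi$ and ${}^\chi M\subseteq M$. Then $S_\alpha$ is an $\alpha$-system in $M$, and $(S_\alpha,j^{-1}\uhr j[X])\in j(\C_\alpha(X))$.

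This poset is $\chi^+$-closed. So the pair has an extension $c^*=(S_\alpha,f^*)$ which lies in $j(D)$ for every dense open $D\subseteq\C_\alpha(X)$. Put $U_\alpha=\{Z\mid c^*\in j(Z)\}$.

Clause (S1) is clear. Since $f^*(j(x))=x$, (S2) holds, and (S3) is witnessed by $x=j(c\mapsto y_c)(c^*)\in X$. If $A$ is as in (S4), then $|A|\le\theta_\beta$, so $j(A)$ is obtained from $A$ by renaming each $x$ as $j(x)$. Hence $f^*_*j(A)=A$. As the first coordinate of $c^*$ is $S_\alpha$, this gives (S4).
\end{proof}

\subsection{The forcing}

\begin{definition}
Let $S$ be an $\eta$-system. A condition of $\po(S)$ is a pair $p=(a,\la A_\alpha\mid\alpha<\eta\ra)$ with $a\subseteq\eta$ finite. The levels in $a$ are called \emph{chosen} and the others \emph{pending}. For chosen $\alpha$ we require that $A_\alpha$ be a singleton $\{(T_\alpha,f_\alpha)\}$. Put $T_\eta=S$, and let $n_p(\alpha)$ be the least member of $a\cup\{\eta\}$ above $\alpha$. For every $\alpha<\eta$ we require:
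\begin{enumerate}
\item $A_\alpha$ is an antichain in $\C_\alpha(X^T)$, where $T=T_{n_p(\alpha)}$;
\item if $\alpha$ is pending, then $A_\alpha$ is large in $T$.
\end{enumerate}
Let $\pi^p_{\alpha,\gamma}=f_{\gamma_1}\circ\dots\circ f_{\gamma_n}$, where $\gamma_1<\dots<\gamma_n$ are the chosen levels in $(\alpha,\gamma)$. If there are none, this is the identity.

We put $q\le p$ if $a^p\subseteq a^q$, and for every $\alpha<\eta$ and $(T,f)\in A^q_\alpha$ there is $(T,g)\in A^p_\alpha$ with
$$g\subseteq f\circ\pi^q_{\alpha,n_p(\alpha)} .$$
If in addition $a^q=a^p$, then $q$ is a \emph{direct} extension, $q\le^*p$. A condition is \emph{pure} if $a=\emptyset$.
\end{definition}

The order is transitive. Indeed, suppose $r\le q\le p$. Each factor $f^q_\gamma$ of $\pi^q_{\alpha,n_p(\alpha)}$ is contained in $f^r_\gamma\circ\pi^r_{\gamma,n_q(\gamma)}$, and we can compose these inclusions.

If $\alpha$ is chosen in $p$, we write $p=r\fr c\fr u$. Here $A_\alpha=\{c\}$, $r=p\uhr\alpha\in\po(T^c)$, and the \emph{upper part} $u$ is $p\uhr(\alpha,\eta)$. Any other member of $\po(T^c)$ may be substituted for $r$. Below $p$, the forcing is the product of $\po(T^c)$ below $r$ with the part from level $\alpha$ on. Notice that $|\po(T^c)|<\theta_\alpha$. Under $\le^*$, the pairs $(c,u)$ are $\theta_\alpha$-closed and the upper parts are $\theta_{\alpha+1}$-closed.

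We shall use the following standard consequence of closure and chain condition.
\begin{itemize}
\item[($*$)] Suppose a set $E$ of pairs $(c,u)$ is dense and open for $\le^*$, among the pairs with $c\in\C_\alpha(X)$ and $u\le^*u_0$. Then for some $u\le^*u_0$ the set $\{c\mid(c,u)\in E\}$ is dense and open.
\end{itemize}
To see this, choose pairs $(c_i,u_i)\in E$ with the $c_i$ pairwise incompatible and the $u_i$ decreasing, for as long as possible. The process stops before $\theta_\alpha^+$. Take $u$ below all the $u_i$.

\begin{lemma}\label{lem-cc}
If $S$ is an $\eta$-system, then every antichain of $\po(S)$ has size at most $\sigma_\eta$.
\end{lemma}

\begin{proof}
Any two pure conditions are compatible. So are $r\fr c\fr u$ and $r\fr c'\fr u'$, if $\alpha$ is the last chosen level of both and $c,c'$ are compatible. Since $r\in V_{\theta_\alpha}$, an antichain has at most $\theta_\alpha$ members whose last chosen level is $\alpha$.
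\end{proof}

Let $S$ be a system of length greater than $\alpha$, and let $r\in\po(S\uhr\alpha)$. The \emph{top block} of $r$ consists of the levels $\beta<\alpha$ with $n_r(\beta)=\alpha$. Let $\supp(r)$ be the union of the sets $\supp(A^r_\beta)$ over the top block. It has size at most $\sigma_\alpha$. We obtain $f_*r$ by applying $f_*$ to the antichains of the top block. The order is invariant under renaming: if $f$ is defined and one-to-one on $\supp(r)\cup\supp(r')$, then $f_*r'\le f_*r$ implies $r'\le r$.

By (S4), $f^c_*r\in\po(T^c)$ for almost every $c\in\C_\alpha(X^S)$. The next lemma is a converse.

\begin{lemma}\label{lem-int}
Suppose $r_c\in\po(T^c)$ for almost every $c\in\C_\alpha(X^S)$. Then there is $r\in\po(S\uhr\alpha)$ such that $r_c=f^c_*r$ for almost every $c$.
\end{lemma}

\begin{proof}
We may assume that $\supp(r_c)$ has a constant size $\rho\le\sigma_\alpha$. Enumerate it as $\la y^c_i\mid i<\rho\ra$ without repetitions. Renaming each $y^c_i$ as $i$ turns $r_c$ into a member of $V_{\sigma_\alpha+\omega}$. By completeness this member has a constant value $t$ almost everywhere.

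By (S3) there are $x_i\in X^S$ such that, for almost every $c$, $y^c_i=f^c(x_i)$ for all $i<\rho$. The $x_i$ are distinct. Let $r$ be obtained from $t$ by renaming each $i$ as $x_i$. Then $f^c_*r=r_c$ almost everywhere. By (S4), the pending antichains in the top block of $r$ are large in $S$, so $r$ is a condition.
\end{proof}

Let $\alpha$ be pending in $p$, and work in the system $T_{n_p(\alpha)}$. Call $c$ \emph{admissible} for $p$ if it extends a member of $A^p_\alpha$, and $f^c_*(p\uhr\alpha)$ is defined and belongs to $\po(T^c)$. The admissible $c$ form an open set of measure one. For such $c$ put
$$p_{\la c\ra}=f^c_*(p\uhr\alpha)\fr c\fr p\uhr(\alpha,\eta).$$
Then $p_{\la c\ra}\le p$. In particular, every level is chosen on a dense set.

\begin{lemma}\label{lem-step}
Suppose $\alpha$ is pending in $p$ and all members of $A^p_\alpha$ are admissible. If $q\le p$ and $\alpha$ is chosen in $q$, then $q\le p_{\la c\ra}$ for some $c\in A^p_\alpha$. Hence these conditions are predense below $p$.
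\end{lemma}

\begin{proof}
Let $F=f^q_\alpha\circ\pi^q_{\alpha,n_p(\alpha)}$. There is $c\in A^p_\alpha$ with $T^c=T^q_\alpha$ and $f^c\subseteq F$. Only the levels $\beta$ in the top block of $p\uhr\alpha$ need to be checked. Given $(T,f)\in A^q_\beta$, there is $(T,g)\in A^p_\beta$ with $g\subseteq f\circ\pi^q_{\beta,\alpha}\circ F$. Since $F$ agrees with $f^c$ on $\dom(g)$, the renaming of $g$ by $f^c$ is contained in $f\circ\pi^q_{\beta,\alpha}$, as required.
\end{proof}

From now on $S$ is a $\kappa$-system on $\lambda$, and $\po=\po(S)$. This poset has size at most $\lambda^\kappa$, and it is $\kappa^+$-c.c.\ by Lemma \ref{lem-cc}.

\subsection{The Prikry property}

\begin{proposition}\label{prop-prikry}
Let $D\subseteq\po$ be open. Suppose that $q\in D$ whenever some subset of $D$ of size less than $\kappa$ is predense below $q$. Then every $p$ has a direct extension which either belongs to $D$ or has no extension in $D$.
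\end{proposition}

\begin{proof}
We construct a $\le^*$-decreasing sequence $\la p_\alpha\mid\alpha\le\kappa\ra$ with $p_0=p$ and $p_\beta\uhr\alpha=p_\alpha\uhr\alpha$ for $\alpha\le\beta$. At a limit stage $\delta$ the levels below $\delta$ have stabilized, and at the other levels we use closure. If $\alpha$ is chosen, let $p_{\alpha+1}=p_\alpha$.

Suppose that $\alpha$ is pending, and work in the system $T_{n_p(\alpha)}$. Call a pair $(c,u)$, with $u\le^*p_\alpha\uhr(\alpha,\kappa)$, \emph{settled} if for all $r\in\po(T^c)$, $c'\le c$ and $u'\le^*u$,
$$r\fr c'\fr u'\in D\quad\Longrightarrow\quad r\fr c\fr u\in D .$$
The settled pairs form an open set. They are dense, because we can deal with the fewer than $\theta_\alpha$ conditions $r$ one after another.

By ($*$) there are $u_\alpha$ and a large antichain $A$ of admissible $c$ for which $(c,u_\alpha)$ is settled. For $c\in A$ let
$$K(c)=\{a^r\mid r\le f^c_*(p_\alpha\uhr\alpha)\text{ and }r\fr c\fr u_\alpha\in D\}\subseteq[\alpha]^{<\omega}.$$
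There are fewer than $\theta_\alpha$ possible values, so $K$ is constant on a large $A^*_\alpha\subseteq A$. Let $p_{\alpha+1}$ consist of $p_\alpha\uhr\alpha$, the antichain $A^*_\alpha$ at the pending level $\alpha$, and $u_\alpha$.

Put $p^*=p_\kappa$, and suppose that it has an extension in $D$. Choose such an extension $q$ with $|a^q|$ minimal. It suffices to show that $a^q=a^p$. Suppose not, and let $\alpha=\max(a^q\setminus a^p)$.

By Lemma \ref{lem-step}, $q\le p^*_{\la c_0\ra}$ for some $c_0\in A^*_\alpha$. Above $\alpha$ this extension is direct. Since $(c_0,u_\alpha)$ is settled, $(q\uhr\alpha)\fr c_0\fr u_\alpha\in D$. Thus $a^q\cap\alpha\in K(c_0)$.

As $K$ is constant, for each $c\in A^*_\alpha$ we can choose $r_c$ such that
$$r_c\le f^c_*(p^*\uhr\alpha),\qquad a^{r_c}=a^q\cap\alpha,\qquad r_c\fr c\fr u_\alpha\in D .$$
Put $r_{c'}=r_c$ for $c'\le c$. The three properties then hold for almost every $c$.

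Let $r$ be given by Lemma \ref{lem-int}. Consider the $c$ below a member of $A^*_\alpha$ such that $f^c$ is defined and one-to-one on $\supp(r)\cup\supp(p^*\uhr\alpha)$, and $f^c_*r=r_c$. They form an open set of measure one. Let $A'$ be a large antichain inside it. By invariance under renaming, $r\le p^*\uhr\alpha$.

Let $q'$ consist of $r$, the antichain $A'$ at the pending level $\alpha$, and $p^*\uhr(\alpha,\kappa)$. Then $q'\le p^*$ and $a^{q'}=a^q\setminus\{\alpha\}$. For each $c\in A'$, the condition $q'_{\la c\ra}$ extends $r_c\fr c\fr u_\alpha$ and so lies in $D$. These conditions are predense below $q'$ by Lemma \ref{lem-step}, and there are at most $\theta_\alpha$ of them. Hence $q'\in D$, contrary to the minimality of $|a^q|$.
\end{proof}

Call an open set \emph{directly dense} if it contains a direct extension of every condition. Apply Proposition \ref{prop-prikry} to $\{q\mid q\force\varphi\}$. It shows that the conditions deciding a statement $\varphi$ are directly dense. Next apply it to the set of conditions forcing a bound below $\kappa$ on a given name for an ordinal less than $\kappa$. This set is dense, so it too is directly dense.

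\subsection{The generic extension}

Let $G\subseteq\po$ be generic. For $\alpha<\kappa$, the conditions $q\in G$ in which $\alpha$ is chosen determine a system $T_\alpha$, together with
$$G_\alpha=\{q\uhr\alpha\mid q\in G,\ \alpha\in a^q\},\qquad
F_\alpha=\bigcup\{f^q_\alpha\circ\pi^q_{\alpha,\kappa}\mid q\in G,\ \alpha\in a^q\}.$$
The set $G_\alpha$ is generic for $\po(T_\alpha)$. By density, $F_\alpha$ is a total function from $\lambda$ to $X^{T_\alpha}$. We say that $c\in\C_\alpha(\lambda)$ is \emph{realized} if $T^c=T_\alpha$ and $f^c\subseteq F_\alpha$. An antichain has at most one realized member.

If $B=\la B_\alpha\mid\alpha<\kappa\ra$ is a pure condition, $c\in B_\alpha$ and $r\in\po(T^c)$, write
$$B(r,c)=r\fr c\fr B\uhr(\alpha,\kappa).$$

\begin{lemma}\label{lem-gen}
Let $B\in V$ be pure. For all sufficiently large $\alpha<\kappa$ there is a realized $c\in B_\alpha$, and $B(r,c)\in G$ for all $r\in G_\alpha$.
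\end{lemma}

\begin{proof}
By density, some $p\in G$ refines $B$ at all levels above its chosen ones. Let $\alpha$ be such a level and $r\in G_\alpha$. Take $q\le p$ in $G$ with $\alpha$ chosen and $q\uhr\alpha\le r$. There is $c\in B_\alpha$ with $T^c=T_\alpha$ and $f^c\subseteq f^q_\alpha\circ\pi^q_{\alpha,\kappa}$. Then $c$ is realized, and $q\le B(r,c)$ by the definition of the order.
\end{proof}

\begin{lemma}\label{lem-read}
For each $\alpha<\kappa$ and each $\alpha$-system $T\in V_{\theta_\alpha}$, let $\mathcal D_T$ be a family of fewer than $\theta_\alpha$ directly dense sets. Say that $(c,u)$ is \emph{good} if for every $D\in\mathcal D_{T^c}$ the set $\{r\mid r\fr c\fr u\in D\}$ is dense in $\po(T^c)$. Then:
\begin{enumerate}
\item Every pair $(c,u)$ has a good direct extension.
\item There is a pure $B$ such that $(c,B\uhr(\alpha,\kappa))$ is good for all $\alpha<\kappa$ and $c\in B_\alpha$.
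\end{enumerate}
\end{lemma}

\begin{proof}
For (1), list the fewer than $\theta_\alpha$ pairs $(r,D)$. At each step take a direct extension $r'\fr c'\fr u'\in D$ of the current $r\fr c\fr u$, and replace $(c,u)$ by $(c',u')$. Use closure at limits.

For (2), apply ($*$) at each $\alpha$. We get a pure upper part $u_\alpha$ and a dense open set $O_\alpha$ of those $c$ for which $(c,u_\alpha)$ is good. Let $B_\alpha\subseteq O_\alpha$ be a large antichain refining level $\alpha$ of every $u_\beta$ with $\beta<\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-P}]
(a) For an $\alpha$-system $T$, let $\mathcal D_T$ have one member, the set of conditions which bound $\dot h(\alpha)$. Take $B$ from Lemma \ref{lem-read}. There are at most $\theta_\alpha$ conditions $B(r,c)$ with $c\in B_\alpha$. So we can choose $g(\alpha)<\kappa$ above one bound for each of them which forces a bound. For all large $\alpha$, one of these is in $G$, by Lemma \ref{lem-gen} and the genericity of $G_\alpha$. Hence $\force\dot h<^*\check g$.

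It follows that $\kappa$ remains regular. Otherwise, repeating a short cofinal sequence periodically would give a function which is not eventually bounded by any member of $V$.

To see that $\kappa$ remains strong limit, let $\dot Y$ name a subset of some $\gamma<\theta_\alpha$. Apply Lemma \ref{lem-read}(1) at level $\alpha$ to the sets deciding ``$i\in\dot Y$'', for $i<\gamma$. It shows that $Y\in V[G_\alpha]$. Since $|\po(T_\alpha)|<\theta_\alpha$, we get $2^\gamma<\theta_\alpha$ in $V[G]$.

(b) Put $g_x(\alpha)=F_\alpha(x)$ for $x<\lambda$. Let $\dot h$ name a member of $\kk$. For an $\alpha$-system $T$, let $\mathcal D_T$ consist of the sets deciding ``$\dot h(\alpha)=y$'', for $y\in X^T$. Take $B$ from Lemma \ref{lem-read}. For $c\in B_\alpha$ let
$$Y(c)=\{y\in X^{T^c}\mid B(r,c)\force\dot h(\alpha)=y\text{ for some }r\}.$$
Different $y$ require incompatible $r$, so $|Y(c)|\le\sigma_\alpha$ by Lemma \ref{lem-cc}. Put $Y(c')=Y(c)$ for $c'\le c$. Enumerating these sets and applying (S3), we find $Z_\alpha\subseteq\lambda$ of size at most $\sigma_\alpha$ such that $Y(c)\subseteq f^c[Z_\alpha]$ for almost every $c$.

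Let $Z=\bigcup_{\alpha<\kappa}Z_\alpha$, so $|Z|\le\kappa$. Fix $x\notin Z$. By (S2), for each $\alpha$ there is a large antichain $B'_\alpha$ refining $B_\alpha$ whose members $c'$ satisfy $x\in\dom(f^{c'})$ and $f^{c'}(x)\notin Y(c')$.

Apply Lemma \ref{lem-gen} to both $B$ and $B'$. For all large $\alpha$, the realized $c'\in B'_\alpha$ extends the realized $c\in B_\alpha$. Thus $y=g_x(\alpha)$ is not in $Y(c)$. Some $B(r,c)\in G$ decides ``$\dot h(\alpha)=y$'', and it must do so negatively. Hence $h\ne^*g_x$.

(c) For $d\in[\lambda]^\kappa$, a \emph{table over $d$} is a set of fewer than $\kappa$ triples $(r,c,y)$, where $c\in\C_\alpha(d)$ for some $\alpha$, $r\in\po(T^c)$ and $y<\kappa$. Its \emph{value} in $V[G]$ is the least $y$ appearing in a triple with $c$ realized and $r\in G_\alpha$, or $0$ if there is none. There are $\kappa$ tables over $d$. So in $V$ there is a family $\mathcal T_d$ of $\non(\M)^V$ many $\kappa$-sequences of tables over $d$, such that every such sequence agrees unboundedly often with a member of $\mathcal T_d$.

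Given $\dot h$, take $g$ as in (a) and an increasing $k:\kappa\to\kappa$ with $g(i)<\theta_{k(i)}$. For a $k(i)$-system $T$, let $\mathcal D_T$ consist of the sets deciding ``$\dot h(i)=y$'', for $y<g(i)$. At the other levels let it be empty. Take $B$ from Lemma \ref{lem-read}, and put
$$t_i=\{(r,c,y)\mid c\in B_{k(i)},\ B(r,c)\force\dot h(i)=y\}.$$
By Lemma \ref{lem-gen}, the value of $t_i$ is $h(i)$ for all large $i$. All the $t_i$ are tables over one set $d$, which can be taken from a fixed cofinal subset of $[\lambda]^\kappa$. Hence $h$ agrees unboundedly often with the sequence of values of some member of $\mathcal T_d$. This proves (c).
\end{proof}

We can now arrange the prescribed values.

\begin{proof}[Proof of Theorem \ref{thm-forcing}]
First make every $\theta_\alpha$ indestructible under $\theta_\alpha$-directed closed forcing, by an Easton support iteration of Laver preparations \cite{Laver,Apter}. This forcing has size $\kappa$. It preserves the inaccessibility of $\kappa$ and $\GCH$ from $\kappa$ on.

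Next add $\lambda$ Cohen subsets of $\kappa$, and force with the Cummings--Shelah iteration \cite{CS} along the product order $Q=\lambda_b\times\lambda_d$. This iteration has supports of size less than $\kappa$. At each $q\in Q$ it adds a $\kappa$-Hechler function $f_q$ over the extension $W_q$ given by the coordinates below $q$. Both forcings are $\kappa$-directed closed and $\kappa^+$-c.c. In the resulting model $W$, the $\theta_\alpha$ are supercompact, $\bk=\lambda_b$, $\dk=\lambda_d$ and $2^\kappa=\lambda$. Also $\cf([\lambda_n]^\kappa,\subseteq)=\lambda_n$, by the chain condition.

We check that $\non(\M)=\lambda_b$ in $W$. Fix $\phi:\kappa\to\kappa$ taking each value unboundedly often. Any $h\in\kk$ lies in some $W_q$, and some $q'\in\lambda_b\times\{0\}$ is not below $q$. Take a condition whose stem at $q'$ has length $\alpha$. We can decide $h(\alpha)$, and the value at $\alpha$ of the side function at $q'$, without changing the coordinate $q'$. We can then extend the stem so that $\phi(f_{q'}(\alpha))=h(\alpha)$. By density, $\phi\circ f_{q'}$ agrees with $h$ unboundedly often. So $\non(\M)\le\lambda_b$.

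Finally apply Theorem \ref{thm-P} in $W$, with $\lambda_n$ in place of $\lambda$. By (a), $\bk$ and $\dk$ are unchanged. By (b) and (c), $\cov(\M)=\kappa^+$ and $\non(\M)=\lambda_n$. Counting names gives $2^\kappa=\lambda$.
\end{proof}

\section{From $\cov(\M)<\non(\M)$ to the failure of $\SCH$}

We prove Theorem \ref{thm-zfc}. The inequality $\cov(\M)<\non(\M)$ produces two functions, each eventually different from a function computed from the other. Sierpi\'nski's decomposition of the plane under the continuum hypothesis, carried out at many $\delta<\kappa$, will prevent this. A related failure of Fubini's theorem, for a null ideal on $\kappa$, appears in \cite{BGS}.

Let $S$ be a stationary set of infinite cardinals $\delta<\kappa$ with $2^\delta=\delta^+$. For $\delta\in S$ fix a well-ordering $\le_\delta$ of ${}^\delta\delta$ of type $\delta^+$. For $x\in\kk$ let $C_x$ be the club of ordinals closed under $x$. We write $\la\cdot,\cdot\ra$ for G\"odel pairing, under which every infinite cardinal is closed.

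Call a set $D$ of infinite cardinals \emph{thin} if there is a one-to-one function $r_D$ on $D$ with $r_D(\delta)<\delta$. A set containing none of its limit points is thin, by $\delta\mapsto\sup(D\cap\delta)$. By pairing, the union of two thin sets is thin.

For thin $D\subseteq S$ and $x\in\kk$ we define $\Phi_D(x)\in\kk$. Given $\delta\in D\cap C_x$, list the functions $z\le_\delta x\uhr\delta$ as $\la z_\xi\mid\xi<\delta\ra$, allowing repetitions. Put
$$\Phi_D(x)(\alpha)=z_\xi(\alpha)\qquad\text{for }\alpha=\la r_D(\delta),\xi\ra .$$
Let all the other values be $0$.

\begin{lemma}\label{lem-hat}
Let $D,D'\subseteq S$ be thin. If $x\ne^*\Phi_D(y)$ and $y\ne^*\Phi_{D'}(x)$, then $D\cap D'\cap C_x\cap C_y$ is bounded in $\kappa$.
\end{lemma}

\begin{proof}
Let $\delta$ be in this set. If $x\uhr\delta\le_\delta y\uhr\delta$, then $x$ agrees with $\Phi_D(y)$ at a point $\la r_D(\delta),\xi\ra$. Otherwise $y$ agrees with $\Phi_{D'}(x)$ at a point $\la r_{D'}(\delta),\xi\ra$. In either case different $\delta$ give different points. So there are fewer than $\kappa$ such $\delta$.
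\end{proof}

\begin{lemma}\label{lem-thin}
If $K\subseteq\kappa$ is a club of singular cardinals, then $K\setminus C$ is thin for every club $C\subseteq\kappa$.
\end{lemma}

\begin{proof}
Let $\gamma\le\kappa$ be a limit ordinal, and suppose that $K\cap\eta$ is thin, by a function $r_\eta$, for every $\eta<\gamma$. If $C$ is closed and unbounded in $\gamma$, then $(K\cap\gamma)\setminus C$ is thin, by
$$\delta\mapsto\la\sup(C\cap\delta),\ r_{\min(C\setminus\delta)}(\delta)\ra .$$
So it suffices to show by induction that $K\cap\gamma$ is thin for all $\gamma<\kappa$.

Successor steps add at most one point. If $\gamma$ is regular, then $K\cap\gamma$ is bounded in $\gamma$. If $\gamma$ is singular, take $C$ as above of order type $\cf(\gamma)<\min(C)$. Then $K\cap C$ is also thin, by $\delta\mapsto\otp(C\cap\delta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-zfc}]
Recall that $\dk$ is the least size of a base for the club filter modulo bounded sets. Likewise, $\bk$ is the least size of a family of clubs with no unbounded pseudo-intersection. Fix $F\subseteq\kk$ of size $\cov(\M)$ such that every function is eventually different from a member of $F$.

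(1) Suppose the conclusion fails, so that $\cov(\M)<\bk$ and $\dk<\non(\M)$. Let $\{K_i\mid i<\dk\}$ be a base for the club filter, and choose unbounded thin sets $D_i\subseteq S\cap K_i$. Since $\dk<\non(\M)$, there is $y$ such that
$$y\ne^*\Phi_{D_i}(x)\qquad\text{for all }x\in F\text{ and }i<\dk .$$
Since $|F|<\bk$, there is a single $i$ with $K_i\subseteq^*C_x\cap C_y$ for all $x\in F$. Choose $x\in F$ with $x\ne^*\Phi_{D_i}(y)$. Then $D_i\cap C_x\cap C_y$ is unbounded, contradicting Lemma \ref{lem-hat}.

(2) Suppose $\cov(\M)<\non(\M)$, $\cov(\M)<\dk$ and $\bk<\non(\M)$. As $\kappa$ is not Mahlo, we may assume that $S$ is contained in a club of singular cardinals. By Lemma \ref{lem-thin}, $S\setminus C$ is thin for every club $C$.

Let $\{K_i\mid i<\bk\}$ be clubs with no unbounded pseudo-intersection. Choose $y$ such that
$$y\ne^*\Phi_{S\setminus K_i}(x)\qquad\text{for all }x\in F\text{ and }i<\bk .$$
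Since $|F|<\dk$, the closures of the sets $S\cap C_x\cap C_y$, for $x\in F$, are not a base for the club filter. So there is a club $C$ such that $(S\setminus C)\cap C_x\cap C_y$ is unbounded for every $x\in F$.

Choose $x\in F$ with $x\ne^*\Phi_{S\setminus C}(y)$. For some $i$, the set $(S\setminus C)\cap C_x\cap C_y$ has an unbounded part outside $K_i$. This contradicts Lemma \ref{lem-hat} with $D=S\setminus C$ and $D'=S\setminus K_i$.
\end{proof}

\section{The remaining two-valued patterns}

We prove Theorem \ref{thm-complete}. There are ten labelings.

Five have $s(\kappa)$ and $\cov(\M)$ both small. These follow from Theorem \ref{thm-forcing} with $\lambda=\kappa^{++}$, applied to the least inaccessible limit of supercompact cardinals. That cardinal is not Mahlo, and $s(\kappa)>\kappa$ holds only for weakly compact $\kappa$ \cite{Suzuki}.

Two more come from the generalized Cohen and Hechler models \cite{BBFM} at a non-Mahlo $\kappa$. In both, $\cov(\M)=\dk$ is large, and $\bk=\non(\M)$ is respectively small and large.

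It remains to obtain $\bk<\non(\M)=\cov(\M)$, and the two labelings with $s(\kappa)$ large. In this section $V$ is obtained from a model of $\GCH$ by Laver's preparation of a supercompact $\kappa$. So $\GCH$ holds from $\kappa$ on. Laver's proof \cite{Laver} gives the following.
\begin{itemize}
\item[(L)] Let $G$ be generic for a $\kappa$-directed closed poset, and let $\chi$ be sufficiently large. In an extension of $V[G]$ by a $\chi^+$-closed forcing there is an elementary $j:V\to M$ with critical point $\kappa$ and $j(\kappa)>\chi$, such that $M$ is closed under $\chi$-sequences. In particular $G\in M$, and $M$ and $V[G]$ have the same subsets of $\chi$.
\end{itemize}

\subsection{A small bounding number}

\begin{proposition}\label{prop-dual}
In a generic extension of $V$, $\kappa$ is inaccessible, $\bk=\kappa^+$, and $\non(\M)=\cov(\M)=2^\kappa=\kappa^{++}$.
\end{proposition}

We follow the plan of \cite{Sh945}. We keep only a subsequence of the generics of an iteration, and use a supercompact embedding to show that no dominating function is added. The homogeneity needed there comes from Shelah's corrected iteration. We use a pigeonhole argument instead.

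Let $\E_\eta$ be the following iteration of eventually different forcing. A condition $p$ is a function whose domain is a subset of $\eta$ of size less than $\kappa$. Its value at $\xi$ is a pair $(s,F)$. The stem $s$ is in ${}^{<\kappa}\kappa$, and $F$ is a set of fewer than $\kappa$ nice $\E_\xi$-names for partial functions from $\kappa$ to $\kappa$. An extension $q$ may enlarge the domain, the stems and the sets $F$. We require $q\uhr\xi$ to force that each new value of the stem at $\xi$ differs from the corresponding value of every member of the old $F$.

This poset is $\kappa$-directed closed, by taking unions, and $\kappa^+$-c.c., by a $\Delta$-system argument. It adds a sequence $\vec e=\la e_\xi\mid\xi<\eta\ra$. The generic filter consists of the conditions which $\vec e$ obeys: each $e_\xi$ extends $s$ and avoids the members of $F$ beyond $\dom(s)$. We need three standard facts.
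\begin{itemize}
\item[(E1)] For every $h\in\kk\cap V[\vec e\uhr\xi]$ we have $e_\xi\ne^*h$, while $\phi\circ e_\xi$ agrees with $h$ unboundedly often. Here $\phi$ takes each value unboundedly often.
\item[(E2)] Changing fewer than $\kappa$ values $e_\xi(\alpha)$ gives another generic sequence. Indeed, the change lies in $V$, and the corresponding transpositions of values induce an automorphism of the iteration.
\item[(E3)] Let $\Omega=\kappa^{+4}$. Every subset of $\Omega$ of size $\kappa^{++}$ is contained in the range of an increasing $k:\eta\to\Omega$, with $\eta<\kappa^{+3}$, such that $\E_\Omega$ forces $\la e_{k(\xi)}\mid\xi<\eta\ra$ to be $\E_\eta$-generic over $V$.
\end{itemize}
For (E3), include the subset in an elementary submodel of size $\kappa^{++}$, closed under $\kappa$-sequences. Let $k$ be the inverse of its transitive collapse. The collapse contains all conditions and antichains of $\E_\eta$, and computes the order correctly. Hence $k$ sends maximal antichains pointwise onto maximal antichains.

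Put $\lambda=\kappa^{++}$, and let $\vec\beta=\la\beta_i\mid i<\lambda\ra$ be increasing in $\Omega$. A \emph{pattern} of $\vec\beta$ is a pair $(\eta,\la\xi_i\mid i<\lambda\ra)$ such that $k(\xi_i)=\beta_i$ for some $k:\eta\to\Omega$ as in (E3). Given $b:{}^{<\lambda}\Omega\to\Omega$, call $\vec\beta$ \emph{$b$-sparse} if $\beta_i\ge b(\vec\beta\uhr i)$ for all $i$. Such sequences exist for every $b$.

There is a single pattern which, for every $b$, belongs to some $b$-sparse sequence. Otherwise choose for each of the $\kappa^{+3}$ possible patterns a function $b$ excluding it. The pointwise supremum of these functions would exclude all patterns. Fix such a pattern, and let $W=\{\xi_i\mid i<\lambda\}$.

\begin{lemma}\label{lem-nodom}
If $\vec e$ is $\E_\eta$-generic, then no function in $V[\vec e\uhr W]$ dominates $\kk\cap V$.
\end{lemma}

\begin{proof}
Let $\dot g$ be a name for a member of $\kk$, over the complete subalgebra generated by $\vec e\uhr W$. Suppose some condition forces it to be dominating. Take a scale $\la f_\iota\mid\iota<\kappa^+\ra$ in $V$, and conditions forcing $f_\iota\le\dot g$ from a specified point on.

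Thin out to $\kappa^+$ indices with the same point, for which the domains form a $\Delta$-system with root $R$. We may assume that at each $\xi\in R$ the stem $s_\xi$ and the size of $F$ are constant. The remaining $f_\iota$ are still unbounded, so their values at some $\varepsilon$ beyond that point are unbounded in $\kappa$. We can therefore select conditions $\la p_\nu\mid\nu<\kappa\ra$, with distinct indices, such that $p_\nu\force\dot g(\varepsilon)\ge\nu$.

Now let $\la e_\beta\mid\beta<\Omega\ra$ be $\E_\Omega$-generic, and take $j:V\to M$ from (L). Let $p^*=j(\la p_\nu\mid\nu<\kappa\ra)(\kappa)$. Then
$$p^*\force j(\dot g)(\varepsilon)\ge\kappa,\qquad \dom(p^*)\cap j[\eta]=j[R].$$
For $\xi\in R$, the value $p^*(j(\xi))$ has stem $s_\xi$ and fewer than $\kappa$ names.

\emph{A master condition.} Suppose $\vec e^{\,*}$ is $j(\E_\eta)$-generic over $M$, and $t=\la t_\xi\mid\xi<\eta\ra\in M$ is a sequence in $\kk$. Let $\vec e^{\,*}[t]$ be obtained by overwriting $e^*_{j(\xi)}\uhr\kappa$ with $t_\xi$, for each $\xi<\eta$. By (E2) in $M$, it is generic.

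Let $m\in j(\E_\eta)$ have domain $j[\eta]$ and empty stems. At $j(\xi)$ it contains one name for each $t$ as above and each nice $\E_\xi$-name $\dot f\in V$. This is a name for the restriction to $[\kappa,j(\kappa))$ of $j(\dot f)$, as evaluated by $\vec e^{\,*}[t]\uhr j(\xi)$. There are fewer than $j(\kappa)$ such names, so $m$ is a condition.

Suppose $\vec e^{\,*}$ obeys $m$ and $t$ is $\E_\eta$-generic over $V$. We claim that $j$ lifts to an embedding from $V[t]$ to $M[\vec e^{\,*}[t]]$. Let $t$ obey $p$. We check that $\vec e^{\,*}[t]$ obeys $j(p)$, by induction on the coordinate $\xi$. By the induction hypothesis $j$ lifts to $V[t\uhr\xi]$. So for $\dot f$ appearing in $p(\xi)$, the value of $j(\dot f)$ agrees below $\kappa$ with the value of $\dot f$, which $t_\xi$ avoids beyond the stem. From $\kappa$ on it is avoided because of $m$. This proves the claim.

\emph{Choosing $t$.} Let $q_\emptyset$ be the coordinatewise union of $p^*$ and $m$. It extends both, since $m$ imposes nothing below $\kappa$. In $M$ we define conditions $q_{\vec\beta}$ for the sequences $\vec\beta\in V$ in $\Omega$ of length $i\le\lambda$. They will decrease under end-extension. For $i<\lambda$, the condition $q_{\vec\beta}$ will agree with $q_\emptyset$ from coordinate $j(\xi_i)$ on. At limits take unions.

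Given $q_{\vec\beta}$, let $\xi=\xi_i$. Extend $q_{\vec\beta}$ below $j(\xi)$ so as to decide $\dot f\cap(\kappa\times\kappa)$ for every $\dot f$ in $p^*(j(\xi))$. There are no such names unless $\xi\in R$. The decided partial functions lie in $V[\la e_\beta\mid\beta<b_0(\vec\beta)\ra]$ for some $b_0(\vec\beta)<\Omega$, by (L) and the chain condition.

Let $\beta\ge b_0(\vec\beta)$. Then $e_\beta$ eventually avoids all these functions. If $\xi\in R$, modify $e_\beta$ on a bounded set so that it extends $s_\xi$ and avoids them everywhere beyond $\dom(s_\xi)$. Obtain $q_{\vec\beta\fr\beta}$ by installing this function of length $\kappa$ as the stem at $j(\xi)$. For $\beta<b_0(\vec\beta)$, put $q_{\vec\beta\fr\beta}=q_{\vec\beta}$.

By (L), $b_0$ belongs to the $\E_\Omega$-extension of $V$. So it is bounded pointwise by some $b\in V$. Take a $b$-sparse $\vec\beta$ with our pattern, witnessed by $k$. For $\xi\in W$, let $t_\xi$ be the stem installed at $j(\xi)$ along $\vec\beta$. For the other $\xi<\eta$, let $t_\xi=e_{k(\xi)}$. Then $t\in M$, and it differs from $\la e_{k(\xi)}\mid\xi<\eta\ra$ in fewer than $\kappa$ places. Hence $t$ is $\E_\eta$-generic over $V$.

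Let $\vec e^{\,*}$ be generic below $q_{\vec\beta}$. The sequences $\vec e^{\,*}$ and $\vec e^{\,*}[t]$ agree on $j(W)$, so they give $j(\dot g)(\varepsilon)$ the same value. The first obeys $p^*$, so this value is at least $\kappa$. By the claim, the second gives the value of $\dot g(\varepsilon)$ in $V[t]$, which is less than $\kappa$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-dual}]
In $V[\vec e\uhr W]$, $\kappa$ is inaccessible and $2^\kappa\le\kappa^{++}$. By Lemma \ref{lem-nodom}, $\bk=\kappa^+$. By the chain condition, any $\kappa^+$ functions lie in $V[\vec e\uhr(W\cap\xi)]$ for some $\xi\in W$. So (E1) gives $\non(\M)=\cov(\M)=\kappa^{++}$.
\end{proof}

\subsection{A large splitting number}\label{sec-radin}

\begin{proposition}\label{prop-split}
There are generic extensions $V_1\subseteq V_2$ of $V$, in both of which $\kappa$ is measurable and $s(\kappa)=2^\kappa=\kappa^{++}$, such that $\cov(\M)=\kappa^{++}$ in $V_1$ and $\cov(\M)=\kappa^+$ in $V_2$.
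\end{proposition}

\begin{proof}
\emph{The model $V_1$.} This is a variant of S. Kamo's model (see \cite{Zapletal,BG}). For a family $\mathcal B$ of subsets of $V_\kappa$, let $\Q(\mathcal B)$ consist of the pairs $(s,\mathcal A)$, where $s:V_\gamma\to2$ for some $\gamma<\kappa$, and $\mathcal A\in[\mathcal B]^{<\kappa}$. An extension enlarges both parts, and may give the value $1$ to a new point only if it lies in all members of the old $\mathcal A$. The generic set is contained in every member of $\mathcal B$, modulo a set of bounded rank.

Iterate these posets for $\kappa^{++}$ steps, with supports of size less than $\kappa$. Use bookkeeping so that every family of size at most $\kappa^+$ in the final model $V_1$ appears cofinally often. Let $\mathcal B_\xi$ be the family at stage $\xi$, and $a_\xi$ the generic set. The iteration is $\kappa$-directed closed and $\kappa^+$-c.c. It adds Cohen subsets cofinally often, so $\cov(\M)=2^\kappa=\kappa^{++}$ in $V_1$.

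Let $\mu=\kappa^{+3}$, and take $j$ from (L). Form a master condition whose value at $j(\xi)$ is the pair $(s,j[\mathcal B_\xi])$, computed from the images of names for the members of $\mathcal B_\xi$. Here $s$ is the characteristic function, on $V^M_{\mu^+}$, of
$$a_\xi\cup\{x\in V^M_{\mu^+}\setminus V_\kappa\mid x\in j(B)\text{ for all }B\in\mathcal B_\xi\}.$$
Forcing below it lifts $j$ to $V_1$. By closure, the derived normal measure on $\mathcal P_\kappa(\mu)$ belongs to $V_1$. Let $j_1$ be its ultrapower embedding.

The factor map fixes $H_{\mu^+}$ pointwise. So for $x\in H_{\mu^+}\setminus V_\kappa$, the measure $U_x=\{B\subseteq V_\kappa\mid x\in j_1(B)\}$ is also derived from $j$. If $\mathcal B_\xi\subseteq U_x$, then $a_\xi\in U_x$. Thus
\begin{itemize}
\item[($\dagger$)] any $\kappa^+$ members of $U_x$ have a pseudo-intersection in $U_x$.
\end{itemize}
Taking $x=\kappa$ gives $s(\kappa)=\kappa^{++}$ in $V_1$.

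\emph{The model $V_2$.} We use Radin forcing as in \cite[Section 5.1]{GitikHB}. Derive from $j_1$ the measure sequence $\vec U$ of length $(2^\kappa)^+$. So $U(0)=U_\kappa$, and $U(\alpha)=U_{\vec U\uhr\alpha}$ for $\alpha>0$. Conditions have the form $s\fr(\vec U,A)$, where $s\in V_\kappa$ is a finite stem and $A\in\bigcap\vec U$. The forcing is $\kappa^+$-c.c.\ and has the Prikry property. The filter $\bigcap\vec U$ is closed under diagonal intersections. The sequence has a repeat point $\rho$, that is, $\bigcap(\vec U\uhr\rho)=\bigcap\vec U$. Hence $\kappa$ is measurable in the extension $V_2$.

We first show that $s(\kappa)=\kappa^{++}$. Let $\dot X$ name a subset of $\kappa$, and let $p=s\fr(\vec U,A)$. Extend $j_1(p)$ by adding $(\vec U\uhr\rho,A)$ to its stem. Then extend directly to decide ``$\kappa\in j_1(\dot X)$''. Let the new stem be $s'\fr(\vec U\uhr\rho,A')$.

There is $B\in U(\rho)$ such that for each $w\in B$, some condition
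$$s'\fr(w,A'\cap V_{\kappa(w)})\fr(\vec U,A_w)$$
decides ``$\kappa(w)\in\dot X$'' in the same way. Here $\kappa(w)$ is the cardinal on which the sequence $w$ lives. Since $\rho$ is a repeat point, $A'\in\bigcap\vec U$. Intersect $A'$ with the diagonal intersection of the $A_w$, obtaining $A''$. Then $s'\fr(\vec U,A'')$ extends $p$. It forces the same decision for every $w\in B$ on the generic sequence above $s'$.

Given $\kappa^+$ names, choose a maximal antichain of such conditions for each. This involves $\kappa^+$ sets $B$. By ($\dagger$) they have a pseudo-intersection $B^*\in U(\rho)$. The ordinals $\kappa(w)$, for $w\in B^*$ on the generic sequence, form an unbounded set which none of the named sets splits.

Finally we show that $\cov(\M)=\kappa^+$. Let $Z$ be the set of points of order $0$ on the generic sequence. Let $\dot h$ name a function from $Z$ to $V_\kappa^{V_1}$. For inaccessible $\alpha<\kappa$, let $Y_\alpha$ be the set of $y\subseteq\alpha$ in $V_1$ such that some condition $s\fr\alpha\fr(\vec U,A)$ forces $\dot h(\alpha)=y$. Each $s\in V_\alpha$ contributes at most one $y$, so $|Y_\alpha|\le\alpha$. Hence all but at most $\kappa$ sets $x\subseteq\kappa$ in $V_1$ satisfy $x\cap\alpha\notin Y_\alpha$ for $U(0)$-almost every $\alpha$.

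Fix such an $x$. Whenever possible, choose $A_{s,\alpha}$ so that $s\fr\alpha\fr(\vec U,A_{s,\alpha})$ decides ``$\dot h(\alpha)=x\cap\alpha$''. Let $A^*$ be the diagonal intersection of these sets, keeping only those ordinals $\alpha$ with $x\cap\alpha\notin Y_\alpha$. Some $p$ in the generic filter has its top set inside $A^*$.

Suppose an extension $s\fr\alpha\fr u$ of $p$, with $\alpha$ above the stem of $p$, forces $\dot h(\alpha)=x\cap\alpha$. By the Prikry property, $A_{s',\alpha}$ is defined for some direct extension $s'$ of $s$. The condition $s'\fr\alpha\fr(\vec U,A_{s',\alpha})$ is compatible with $s\fr\alpha\fr u$, so its decision is positive. Then $x\cap\alpha\in Y_\alpha$, although $\alpha\in A^*$. This is a contradiction.

So, after identifying $Z$ and $V_\kappa^{V_1}$ with $\kappa$, the functions $\alpha\mapsto x\cap\alpha$ form a Sierpi\'nski family in $V_2$.
\end{proof}

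By \eqref{diagram}, $\bk=\dk=\non(\M)=\kappa^{++}$ in both models. Propositions \ref{prop-dual} and \ref{prop-split} supply the last three labelings, which completes the proof of Theorem \ref{thm-complete}.

\subsection*{Open Questions}

{\bf Question 1}. Is $\kappa^+<\cov(\M)<\non(\M)$ consistent for an inaccessible $\kappa$?\\
Any Sierpi\'nski family makes $\cov(\M)=\kappa^+$, so a different witness is needed.\\

\noindent{\bf Question 2}. What is the exact consistency strength of $\add(\M)<\bk\le\dk<\cof(\M)$?\\
By Theorems \ref{thm-forcing} and \ref{thm-zfc}, it lies between $o(\delta)=\delta^{++}$ and an inaccessible limit of supercompact cardinals.\\

\noindent{\bf Question 3}. Does Theorem \ref{thm-zfc}(2) hold for Mahlo cardinals?\\
Its proof uses that $\kappa$ is not Mahlo only through Lemma \ref{lem-thin}.\\

\noindent{\bf Question 4}. Is $\cov(\M)<s(\kappa)\le\bk<\dk<\non(\M)$ consistent?

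\end{document}
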